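\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Thm}{Theorem}
\newtheorem*{Thm*}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Prop}[Lem]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Lem]{Definition}

\renewcommand\ge{\geqslant} \renewcommand\le{\leqslant}
\newcommand\C{\mathbb C} \newcommand\N{\mathbb N} \newcommand\Q{\mathbb Q}
\newcommand\e{\varepsilon} \newcommand\w{\omega}
\newcommand\tw{\widetilde\omega}
\newcommand\cO{\mathcal O} \newcommand\cB{\mathcal B}
\newcommand\fm{\mathfrak m}
\newcommand\unit{(\mathrm{unit})}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{A local Bezout theorem for Noetherian functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Multiplicity operators bound the number of zeros of a holomorphic
  map $\C^n\to\C^n$ in a polydisc which shrinks to a point as the map
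  acquires a non-isolated zero. Khovanskii conjectured that for
  Noetherian maps an explicit bound survives this degeneration. So far
  this was known in general only with a primitive recursive bound.

  We show that Khovanskii's bound for Pfaffian functions holds,
  locally and without change, for all Noetherian functions. For
  equations of degree $d$ over a chain of order $m$ it has order
  $d^{m+n}$, which is optimal. Even for an isolated zero the best
  previous estimate for $n>1$ had order $d^{2(m+n)}$. When the chain is
  deformed as well, we obtain a bound polynomial in the degrees.
\end{abstract}
\maketitle

\section{Introduction}

Rolle's theorem trades the zeros of a function for those of its
derivative, and it is most useful when the derivative is the simpler of
the two. This happens for Pfaffian functions, which solve triangular
systems of polynomial differential equations. Khovanskii \cite{Kho}
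used it to prove a Bezout-type theorem over the reals, and Gabrielov
\cite{Gab} found a local complex counterpart. In both arguments
triangularity allows one to remove the transcendental functions one at
a time. Our purpose is to show that the local complex theory does not
need triangularity.

The following notation is used throughout. The open polydisc of radius
$r$ about the origin is $D_r^n$, and zeros are counted with
multiplicities. A \emph{Noetherian chain} of order $m$ and degree
$\delta$ is a tuple $\phi=(\phi_1,\dots,\phi_m)$ of functions
holomorphic near $0\in\C^n$ such that
\begin{equation}\label{eq:chain}
  \frac{\partial\phi_j}{\partial x_i}=g_{ij}(x,\phi(x)),\qquad
  g_{ij}\in\C[x_1,\dots,x_n,f_1,\dots,f_m],\quad \deg g_{ij}\le\delta.
\end{equation}
The system~\eqref{eq:chain} is not assumed to be integrable away from
the graph of $\phi$. A \emph{Noetherian function} of degree at most $d$
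is a function $P(x,\phi(x))$ with $P$ a polynomial of degree at most
$d$. Given positive integers $n,m,\delta,d_1,\dots,d_n$, we put
\begin{equation}\label{eq:B}
  A=\sum_{i=1}^n(d_i-1)+\min(m,n)\,\delta,\qquad
  \cB=d_1\cdots d_n\prod_{i=0}^{m-1}(2^iA+1).
\end{equation}
Thus $\cB$ does not exceed Khovanskii's number
\begin{equation}\label{eq:kho}
  2^{m(m-1)/2}\,d_1\cdots d_n\,
  \bigl(d_1+\dots+d_n-n+1+\min(m,n)\,\delta\bigr)^m.
\end{equation}

We start from two known results. The first is due to Binyamini and
Novikov. Their \emph{multiplicity operators} $M^{(k)}$ are polynomials
in the $k$-jet of a map, which vanish simultaneously exactly at the
zeros of multiplicity greater than $k$.

\begin{Thm*}[I, {\cite[Theorem~1]{BN:mo}}]
  A holomorphic map $F:D_1^n\to\C^n$ of norm at most $1$ has at most
  $k$ zeros in $D_r^n$ whenever $r<C_{n,k}|M^{(k)}(F)(0)|$. Here
  $C_{n,k}>0$ depends only on $n,k$.
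\end{Thm*}

For every $k$ this radius collapses as $F$ approaches a map with a
non-isolated zero. Accordingly, the application to Noetherian maps in
\cite[Theorem~8]{BN:mo} counts zeros in a ball whose radius is a power
of the distance to the degenerate systems. Khovanskii's conjecture,
stated in \cite{GK}, predicts an explicit bound that is insensitive to
this degeneration. Theorem~\ref{thm:disc} below removes the dependence
of the radius on $F$.

The second result is Gabrielov's solution of the conjecture for
Pfaffian chains. By a \emph{deformation} of degrees $d_1,\dots,d_n$ we
mean a holomorphic germ $\psi:(\C^n\times\C,0)\to\C^n$ such that
$\psi_i(\cdot,\e)$ is a Noetherian function of degree at most $d_i$ for
every $\e$. We write $\mu(\psi)$ for the number of isolated zeros of
$\psi(\cdot,\e)$, $\e\ne0$, that tend to the origin as $\e\to0$. The
origin need not be an isolated zero of $\psi(\cdot,0)$.

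\begin{Thm*}[II, {\cite[Theorem~2.1]{Gab}}, see also \cite{GV}]
  If each $g_{ij}$ depends only on $x$ and $f_1,\dots,f_j$, then
  $\mu(\psi)$ is at most the number~\eqref{eq:kho}.
\end{Thm*}

Our main result is that the hypothesis can be deleted.

\begin{Thm}\label{thm:main}
  For every Noetherian chain of order $m$ and degree $\delta$, and
  every deformation $\psi$ of degrees $d_1,\dots,d_n$, we have
  $\mu(\psi)\le\cB$. In particular, an isolated common zero of $n$
  Noetherian functions of these degrees has multiplicity at most $\cB$.
\end{Thm}

Up to a factor depending only on $m$ and $n$, the bound is
$d_1\cdots d_n(\max_id_i+\delta)^m$. This is optimal in all of
$d_1,\dots,d_n,\delta$ simultaneously
(Proposition~\ref{prop:lower}). One may also deform the chain itself.

\begin{Thm}\label{thm:vary}
  Let $\phi(x,\e)$ be a holomorphic germ
  satisfying~\eqref{eq:chain} for each $\e$, where the coefficients of
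  the $g_{ij}$ are now holomorphic in $\e$. Let
  $\psi_i=P_i(x,\phi(x,\e),\e)$, where $P_i$ is a polynomial in $(x,f)$
  of degree at most $d_i$ with coefficients holomorphic in $\e$. Then
  \begin{equation}
    \mu(\psi)<(\cB+1)^E,\qquad E=\sum_{j=0}^n\binom mj\le(m+1)^n.
  \end{equation}
\end{Thm}

These two theorems give the promised form of Theorem~(I).

\begin{Thm}\label{thm:disc}
  Fix $n,m,\delta,d_1,\dots,d_n$, and consider maps
  $F=(F_1,\dots,F_n)$ with $F_i$ Noetherian of degree at most $d_i$.
  \begin{enumerate}
  \item For each chain there is $r>0$ such that every such $F$ has at
    most $\cB$ isolated zeros in $D_r^n$.
  \item For each $\rho>0$ there is $r>0$ such that, for every chain
    with $\phi(0)=0$ and with the coefficients of the $g_{ij}$ bounded
    by $\rho$, every such $F$ has fewer than $(\cB+1)^E$ isolated zeros
    in $D_r^n$.
  \end{enumerate}
\end{Thm}

We compare these statements with earlier work, writing $d=\max_id_i$.
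For $n=1$ the order $d^{m+1}$ is due to Nesterenko \cite{Nes}, and
Binyamini \cite{Bin:morse} obtained it with a constant simply
exponential in $m$. Bounds uniform in the trajectory were given by
Novikov and Yakovenko \cite{NY}. For $n>1$ and an isolated zero,
multiplicity operators give $(2d\delta)^{n(n+1)^{2m}(m+n)^m}$
\cite[Theorem~7]{BN:mo}. The best estimate known to us in this case, of
order $d^{2(m+n)}$, is that of Gabrielov and Khovanskii \cite{GK}.

For non-isolated zeros, Binyamini and Novikov \cite{BN:def} proved the
bound
\begin{equation*}
  \bigl(\max\{d,\delta\}(m+n)\bigr)^{16(m+n)^{20n+3}}
\end{equation*}
when the dependence on $\e$ is itself Noetherian. Over number fields,
polynomial bounds involving heights and the distance to the degenerate
locus appear in \cite{Bin:fol}. The general conjecture was settled by
Binyamini \cite{Bin:LN}, who also allows the chain to vary and controls
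the radius, but whose bound is only shown to be primitive recursive.

Our proof follows the elimination scheme of Khovanskii and Gabrielov.
From \cite{Gab} (see also the account in \cite{Bin:pfaff}) we take the
smoothing deformation, the reduction to a surface, and the essential
device of differentiating in $\e$ as well as along the curves of the
family. The new ingredient replaces the flag of integral manifolds that
triangularity provides. We cut instead by generic linear combinations
of the equations of the graph of $\phi$. These sections are not
integral manifolds, but we show that the error is invisible to
logarithmic differential forms on a resolution.

\section{Zeros of deformations}

Put $N=n+m$ and $z=(x,f)\in\C^N$. Let $\cO=\C\{z,\e\}$, with maximal
ideal $\fm$, and let $R=\C\{\e\}[z]$. The degree of an element of $R$
is its degree in $z$.

\subsection{The counting function}

For $F\in\cO^N$, let $\Gamma_i$ be the one-dimensional components of
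the germ $\{F=0\}$ that are not contained in $\{\e=0\}$, and let
$\nu_i$ be the length of $\cO/(F)$ along $\Gamma_i$. We set
\begin{equation}
  \mu(F)=\sum_i\nu_i\ord_{\Gamma_i}\e.
\end{equation}
Components of higher dimension contribute no isolated points to the
fibers of $\e$. Hence, for any small ball about the origin and any
$\e\ne0$ small enough in terms of that ball, $\mu(F)$ is the number of
isolated zeros of $F(\cdot,\e)$ in the ball. We need the following
standard stability property.

\begin{Lem}\label{lem:stable}
  For each $F\in\cO^N$ there is $L_0$ such that
  $\mu(F+\e^LF')\ge\mu(F)$ for all $L\ge L_0$ and all $F'\in\cO^N$.
\end{Lem}
\begin{proof}
  Assume $\mu(F)>0$. For small real $\e>0$ let $Z_\e$ be the fiber of
  $\bigcup\Gamma_i$. Let $3r(\e)$ be the smaller of $\e$ and the least
  distance from a point of $Z_\e$ to another zero of $F(\cdot,\e)$. The
  balls of radius $r(\e)$ about the points of $Z_\e$ are disjoint and
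  tend to the origin. The minimum of $\|F(\cdot,\e)\|$ on their
  boundaries is a positive subanalytic function of $\e$. By the
  \L ojasiewicz inequality \cite{BM:sub} it exceeds $\e^{L_0-1}$ for
  some $L_0$ and all small $\e$. By Rouch\'e's theorem, for small $\e$
  the map $F+\e^LF'$ has $\mu(F)$ zeros in these balls, all of them
  isolated.
\end{proof}

\subsection{Generic sections}

We work in the setting of Theorem~\ref{thm:vary}. After a translation
we may assume $\phi(0,0)=0$. We call the chain \emph{constant} if
$\phi$ and the $g_{ij}$ do not depend on $\e$. This case covers
Theorem~\ref{thm:main}. Indeed, the Noetherian functions of degree at
most $d_i$ form a finite-dimensional space. The coordinates of
$\psi_i(\cdot,\e)$ in a basis of this space are linear combinations of
finitely many Taylor coefficients, so they are holomorphic in $\e$.

Fix an integer $M\ge1$ and put
\begin{equation}
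  \pi_0=\e^M,\qquad \pi_j=f_j-\phi_j(x,\e)\quad(1\le j\le m),\qquad
  I=(\pi_0,\dots,\pi_m)\subset\fm.
\end{equation}
Then $\mu(\psi)=\mu(P_1,\dots,P_n,\pi_1,\dots,\pi_m)$. Define one-forms
by $\w_0=\tw_0=d\pi_0$ and
\begin{equation}
  \w_j=df_j-\sum_ig_{ij}(z,\e)\,dx_i,\qquad
  \tw_j=\w_j-\frac{\partial\phi_j}{\partial\e}\,d\e\qquad(1\le j\le m).
\end{equation}
The $\w_j$ have coefficients in $R$, and $\tw_j=\w_j$ for a constant
chain. For $j\ge1$, equation~\eqref{eq:chain} gives
$\tw_j-d\pi_j=\sum_i\bigl(g_{ij}(x,\phi,\e)-g_{ij}(x,f,\e)\bigr)dx_i$.
Therefore
\begin{equation}\label{eq:cong}
  \tw_j-d\pi_j\in\sum_{i=1}^n I\,dx_i\qquad(0\le j\le m).
\end{equation}

For a linear form $\lambda$ on $\C^{m+1}$ we write $\lambda(\pi)$ and
$\lambda(\tw)$ for the corresponding combinations of the $\pi_j$ and of
the $\tw_j$.

\begin{Def}
  Let $0\le k\le m$ and $P\in R^{N-k}$. For a tuple
  $\ell=(\ell_1,\dots,\ell_k)$ of linear forms on $\C^{m+1}$ put
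  \begin{equation*}
    \mu(P;\ell)=\mu\bigl(P,\ell_1(\pi),\dots,\ell_k(\pi)\bigr).
  \end{equation*}
  Let $\mu_k(P)\in\N\cup\{\infty\}$ be the least number bounding
  $\mu(P;\ell)$ for all $\ell$ outside a set of Lebesgue measure zero.
  We call $P$ \emph{regular} if $dP=dP_1\wedge\dots\wedge dP_{N-k}$ has
  no zeros on $\{P=0,\ \e\ne0\}$.
\end{Def}

\begin{Lem}\label{lem:reduce}
  \begin{enumerate}
  \item If $P\in R^n$ and $M$ is large enough, then
    $\mu(P,\pi_1,\dots,\pi_m)\le\mu_m(P)$.
  \item For $P\in R^{N-k}$ there are vectors $\zeta_L\in\C^{N-k}$,
    $L\ge1$, such that each $P-\e^L\zeta_L$ is regular and
    $\mu_k(P)\le\sup_L\mu_k(P-\e^L\zeta_L)$.
  \end{enumerate}
\end{Lem}
\begin{proof}
  For almost every $\ell$, the functions
  $\ell_1(\pi),\dots,\ell_m(\pi)$ span the same space as
  $\pi_j-c_j\e^M$, $1\le j\le m$, for some constants $c_j$. Since $L_0$
  in Lemma~\ref{lem:stable} does not depend on $F'$, this gives (1).

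  For (2), use Sard's theorem to choose a regular value $\zeta_L$ of
  $\e^{-L}P$ on $\{\e\ne0\}$. For each $\ell$, Lemma~\ref{lem:stable}
  gives $\mu(P;\ell)\le\mu(P-\e^L\zeta_L;\ell)$ for large $L$. It
  remains to note that a countable union of null sets is null.
\end{proof}

Finally, extend the sequence of degrees by $d_{n+1+i}=2^iA+1$ for
$0\le i<m$. Then
\begin{equation}\label{eq:degrees}
  d_{s+1}=1+\sum_{i=1}^s(d_i-1)+\min(m,n)\,\delta\quad(n\le s<N),
  \qquad \cB=d_1\cdots d_N.
\end{equation}

\section{A Rolle inequality without triangularity}\label{sec:rolle}

In this section $1\le k\le m$, and $P\in R^{N-k}$ is regular with
$\deg P_i\le d_i$. We write $\ell'=(\ell_1,\dots,\ell_{k-1})$ and
$t=\ell_k(\pi)$.

Here is the plan. The equations $P=0$, $\ell'(\pi)=0$ define a
one-parameter family of curves, on which we must count the zeros of
$t$. This number depends only on the behavior of $t$ at the ends of the
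curves. There $t$ is a monomial times a unit, and a generic logarithmic
vector field multiplies it by a unit. The resulting derivative of $t$
is a quotient of two Jacobians, and we show that these can be computed
from the $\tw_j$ instead of the $d\pi_j$.

\subsection{Resolution and ends}

Let $W$ be the closure of $\{P=0,\ \e\ne0\}$ in a small neighborhood of
the origin. We assume $0\in W$, since otherwise $\mu(P;\ell)=0$ for all
$\ell$. The space $W$ has pure dimension $k+1$ and is smooth outside
$\{\e=0\}$.

We apply Hironaka's theorem, in the analytic form of \cite{BM:res}, to
$W$ and the product of the ideals $(\e)$, $I$ and $\fm$. After
shrinking $W$, it gives a manifold $X$ and a proper map $\sigma:X\to W$
with the following properties:
\begin{itemize}
\item $\sigma$ is biholomorphic over $\{\e\ne0\}$;
\item $\Delta=\{\e=0\}\subset X$ is a divisor with simple normal
  crossings;
\item the ideals $I\cO_X$ and $\fm\cO_X$ are locally principal.
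\end{itemize}
We omit $\sigma^*$ from the notation. Both $I$ and $\fm$ contain a
power of $\e$, so their zero sets in $X$ are unions of components of
$\Delta$. The zero set of $\fm$ is the compact set $Y=\sigma^{-1}(0)$.

Let $H_i\subset X$ be the divisor defined locally by $\ell_i(\pi)$
divided by a generator of $I\cO_X$. These divisors move in a linear
system without base points. By the Bertini--Sard theorem, for almost
every $\ell$ the $H_i$ are smooth and $\Delta+H_1+\dots+H_k$ has simple
normal crossings. We call such $\ell$ \emph{admissible}, and fix one.
Put
\begin{equation}
  S=H_1\cap\dots\cap H_{k-1},\qquad C=S\cap Y,
\end{equation}
with $S=X$ if $k=1$. Then $S$ is a smooth surface, which we regard as a
germ along the compact curve $C$ (both may be empty). The map $\sigma$
identifies $S\setminus\Delta$ with the analytic space defined by
$P=0$, $\ell'(\pi)=0$ in $\{\e\ne0\}$.

\begin{Def}
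  An \emph{end} is a point $q\in C$ lying on a component of $\Delta$
  that is not contained in $Y$.
\end{Def}

There are finitely many ends. Through an end $q$ pass
$H_1,\dots,H_{k-1}$, a component $\{v=0\}$ of $Y$, and another
component $\{u=0\}$ of $\Delta$. These are already $k+1$ divisors, so
neither $H_k$ nor any further component of $\Delta$ passes through $q$.
Hence $t$ generates $I\cO_{X,q}$, and
\begin{equation}
  u,\quad v,\quad w_i=\ell_i(\pi)/t\quad(1\le i<k)
\end{equation}
are coordinates at $q$, in which $S=\{w=0\}$. Moreover
\begin{equation}\label{eq:monomials}
  \e=u^av^b\cdot\unit,\qquad t=u^\alpha v^\beta\cdot\unit,\qquad
  \fm\cO_{X,q}=(v^c),
\end{equation}
with $a,b,c,\beta>0$ and $\alpha\ge0$. The exponents depend on $q$, and
we add a subscript when necessary.

\subsection{Counting zeros at the ends}

Suppose that $h\in\cO$ does not vanish identically on the germ $(S,q)$.
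Write $h|_S=u^ih_1$ with $h_1(0,v)\not\equiv0$, let $j$ be the order of
$h_1(0,v)$ at $v=0$, and put
\begin{equation}
  \ind_q(h)=aj-bi.
\end{equation}
The index is additive in products and vanishes on units. In particular
$\ind_q(t)=a\beta-b\alpha$. The next lemma is a form of the argument
principle, or of the reciprocity law for tame symbols.

\begin{Lem}\label{lem:index}
  If $h\in\cO$ does not vanish identically on $(S,q)$ for any end $q$,
  then
  \begin{equation*}
    \mu\bigl(P,\ell_1(\pi),\dots,\ell_{k-1}(\pi),h\bigr)=\sum_q\ind_q(h).
  \end{equation*}
\end{Lem}
\begin{proof}
  Every connected component of $C$ contains an end. Otherwise $\e$
  would be proper on a neighborhood of that component in $S$, and
  $\sigma$ would embed a nearby fiber, which is a compact curve, in
  $\C^N$. So $h$ does not vanish identically on any component of $S$.

  Let $B_q$ be the germ of the curve $\{u=0\}\cap S$ at the end $q$. On
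  $S$ write
  \begin{equation*}
    \dv\e=D_\e+\sum_qa_qB_q,\qquad \dv h=Z+D_h+\sum_qi_qB_q,
  \end{equation*}
  where $D_\e,D_h$ are supported on $C$ and $Z$ has no component in
  $\Delta$. Since $\sigma$ is proper and biholomorphic off $\Delta$,
  the number to be computed is $Z\cdot\dv\e$. A compact curve has zero
  intersection number with a principal divisor, so
  $D_h\cdot\dv\e=D_\e\cdot\dv h=0$. Also $(Z+D_h)\cdot B_q=j_q$ and
  $D_\e\cdot B_q=b_q$. Therefore
  \begin{align*}
    Z\cdot\dv\e&=(Z+D_h)\cdot D_\e+\sum_qa_q\,(Z+D_h)\cdot B_q\\
    &=-\sum_qi_qb_q+\sum_qa_qj_q.\qedhere
  \end{align*}
\end{proof}

\subsection{Jacobians at an end}

For a holomorphic $(k+1)$-form $\xi$ on $(\C^{N+1},0)$ define
$[\xi]\in\cO$ by
\begin{equation*}
  dP\wedge\xi=[\xi]\,dz_1\wedge\dots\wedge dz_N\wedge d\e.
\end{equation*}
Since $P$ is regular, there is a nowhere vanishing top form $\varrho$
on $W\setminus\{\e=0\}$, independent of $\xi$, such that
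\begin{equation}\label{eq:residue}
  \xi|_W=[\xi]\,\varrho.
\end{equation}
Let $y$ be a linear form in $z$, and let
$\lambda=(\lambda_1,\dots,\lambda_k)$ be a second tuple of linear forms
on $\C^{m+1}$. Put
$\xi_\lambda=\lambda_1(\tw)\wedge\dots\wedge\lambda_{k-1}(\tw)$ and
\begin{equation}\label{eq:jac}
  \begin{aligned}
    G&=[\xi_\lambda\wedge dy\wedge d\e],\\
    J_1&=[\xi_\lambda\wedge\lambda_k(\tw)\wedge y\,d\e],\\
    J_2&=[\xi_\lambda\wedge\lambda_k(\tw)\wedge\e\,dy].
  \end{aligned}
\end{equation}

\begin{Lem}\label{lem:deg}
  The functions $G$ and $J_1$ belong to $R$ and have degree at most
  $d_{N-k+1}$. For a constant chain the same is true of $J_2$.
\end{Lem}
\begin{proof}
  In each case $\tw$ can be replaced by $\w$, either because a factor
  $d\e$ is present or because $\tw=\w$. Up to sign and a factor
  depending only on $\e$, the coefficients of a wedge product of the
  $\w_j$ are minors of the $n\times m$ matrix $(g_{ij})$. So they have
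  degree at most $\min(m,n)\,\delta$. In $dP_i$ the coefficients of the
  $dz_j$ have degree at most $d_i-1$, and that of $d\e$ has degree at
  most $d_i$. The differential $d\e$ occurs exactly once in each term.
  So the total $\sum(d_i-1)+\min(m,n)\,\delta$ is raised by at most
  one, either by the factor $y\,d\e$ or by one of the $dP_i$. Now
  apply~\eqref{eq:degrees}.
\end{proof}

The next lemma is the heart of the proof. It is important that its
auxiliary data come from a countable set which does not depend on
$\ell$. This will allow $\ell'$ to be generic for the new equation.

\begin{Lem}\label{lem:key}
  For each admissible $\ell$ there exist $y$ and $\lambda$ with integer
  coefficients, and an integer $s$, such that the following hold at
  every end $q$.
  \begin{enumerate}
  \item $G$ has no zeros near $q$ on $X\setminus\Delta$.
  \item $J_2+sJ_1=tG\cdot\unit$ in $\cO_{X,q}$.
  \item If $\ind_q(t)\ne0$, then $J_1=tG\cdot\unit$ in $\cO_{X,q}$.
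  \end{enumerate}
\end{Lem}
\begin{proof}
  At an end $q$, one of $z_1,\dots,z_N,\e$ generates
  $\fm\cO_{X,q}=(v^c)$. It is not $\e$, which is divisible by $u$. So
  the linear forms in $z$ that fail to generate this ideal form a
  proper subspace. Choose an integral $y$ outside these finitely many
  subspaces. Then $y=v^c\cdot\unit$ at every end.

  Fix $q$, and let $\Omega$ be the free $\cO_{X,q}$-module with basis
  $du/u$, $dv/v$, $dw_1,\dots,dw_{k-1}$. It contains all holomorphic
  one-forms. We write $\equiv$ for congruence modulo $\fm_q\Omega$,
  where $\fm_q$ is the maximal ideal of $\cO_{X,q}$. The logarithmic
  differentials of $t,\e,y$ lie in $\Omega$. Modulo $\fm_q\Omega$ and
  the span of the $dw_i$, they are respectively
  \begin{equation}\label{eq:dlog}
    \alpha\frac{du}u+\beta\frac{dv}v,\qquad
    a\frac{du}u+b\frac{dv}v,\qquad c\frac{dv}v.
  \end{equation}

  Each $\pi_j$ is divisible by $t$, so $d\pi_j/t\in\Omega$. Each $x_i$
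  is divisible by $v$, so $dx_i\in v\Omega$. Since $t$ generates
  $I\cO_{X,q}$, it follows from~\eqref{eq:cong} that
  $\tw_j/t\in\Omega$ and $\tw_j/t\equiv d\pi_j/t$. As
  $\ell_i(\pi)=tw_i$ and $w_i(q)=0$, we obtain
  \begin{equation}\label{eq:forms}
    \frac{\ell_i(\tw)}t\equiv dw_i+w_i\frac{dt}t\equiv dw_i\quad(i<k),
    \qquad \frac{\ell_k(\tw)}t\equiv\frac{dt}t.
  \end{equation}

  Let $\Theta=dw_1\wedge\dots\wedge dw_{k-1}\wedge\frac{du}u\wedge\frac{dv}v$.
  For any $\lambda$, the three forms in brackets in~\eqref{eq:jac} pull
  back to
  \begin{equation*}
    t^{k-1}y\e\,U_0\Theta,\qquad t^ky\e\,U_1\Theta,\qquad
    t^ky\e\,U_2\Theta,
  \end{equation*}
  with $U_0,U_1,U_2\in\cO_{X,q}$. The values $U_i(q)$ are polynomials
  in $\lambda$. For $\lambda=\ell$, \eqref{eq:dlog}
  and~\eqref{eq:forms} give
  \begin{equation}
    U_0(q)=-ac,\qquad U_1(q)=b\alpha-a\beta=-\ind_q(t),\qquad
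    U_2(q)=c\alpha.
  \end{equation}
  The first number is nonzero. The other two cannot both vanish,
  because $a,c,\beta>0$.

  Integer points are Zariski dense. So we can choose an integral
  $\lambda$ such that, at all ends simultaneously, each $U_i(q)$ that
  is nonzero for $\lambda=\ell$ is still nonzero. Then choose an
  integer $s$ with $U_2(q)+sU_1(q)\ne0$ at all ends. Off $\Delta$ the
  functions $t,y,\e$ and the form $\Theta$ have no zeros near $q$.
  Hence~\eqref{eq:residue} gives (1), and it also gives
  $J_i=tG\,U_i/U_0$ for $i=1,2$, first off $\Delta$ and then everywhere
  by continuity. This proves (2) and (3).
\end{proof}

We can now state the Rolle inequality.

\begin{Prop}\label{prop:rolle}
  Suppose that the chain is constant. Then
  \begin{equation*}
    \mu_k(P)\le\sup\bigl\{\mu_{k-1}(P,J):\ J\in R,\ \deg J\le d_{N-k+1}\bigr\}.
  \end{equation*}
\end{Prop}
\begin{proof}
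  Let $\mathcal J$ be the set of all functions $J_2+sJ_1$ formed with
  integral $y,\lambda,s$. It is countable, and by Lemma~\ref{lem:deg}
  it consists of elements of $R$ of degree at most $d_{N-k+1}$. Almost
  every $\ell$ is therefore admissible and satisfies
  $\mu(P,J;\ell')\le\mu_{k-1}(P,J)$ for all $J\in\mathcal J$.

  For such an $\ell$, take $G$ and $J=J_2+sJ_1$ from
  Lemma~\ref{lem:key}. At every end, neither $G$ nor $J$ vanishes
  identically on $S$, and $\ind_q(t)=\ind_q(J)-\ind_q(G)$. We sum over
  the ends and apply Lemma~\ref{lem:index} to $t$, $J$ and $G$:
  \begin{equation*}
    \mu(P;\ell)=\mu(P,J;\ell')-\mu(P,G;\ell')\le\mu_{k-1}(P,J).\qedhere
  \end{equation*}
\end{proof}

\section{Estimates for Noetherian systems}

\subsection{A constant chain}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  We show by induction on $k=0,\dots,m$ that $\mu_k(P)\le\cB$ for every
  $P\in R^{N-k}$ with $\deg P_i\le d_i$. For $k=0$ this is the Bezout
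  theorem: $N$ polynomials in $N$ variables have at most
  $d_1\cdots d_N=\cB$ isolated common zeros. For $k\ge1$,
  Lemma~\ref{lem:reduce}(2) lets us assume that $P$ is regular, and
  Proposition~\ref{prop:rolle} reduces the claim to the case $k-1$.

  The case $k=m$, with $M$ as in Lemma~\ref{lem:reduce}(1), gives
  $\mu(\psi)\le\cB$. The assertion on isolated zeros is the case of a
  deformation independent of $\e$.
\end{proof}

\subsection{A varying chain}

When the chain varies, $J_2$ involves $\partial\phi/\partial\e$ and
need not be a polynomial. We are left with $J_1/G$, which describes $t$
only at the ends of nonzero index. We therefore estimate the positive
indices separately, using fractional powers of $\e$.

If $\kappa>0$ is rational with denominator $Q$, an expression such as
$\mu(P,h_1-\e^\kappa h_2;\ell')$ is understood after substituting
$\e^Q$ for $\e$ everywhere. This produces data of the same kind and the
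same degrees, with $M$ replaced by $QM$.

\begin{Lem}\label{lem:level}
  In the notation of Section~\ref{sec:rolle}, let $h_1,h_2\in R$ and
  let $\kappa>0$ be rational. Let $\mathcal Q$ be a set of ends.
  Suppose that near each $q\in\mathcal Q$ the function $h_2$ has no
  zeros on $S\setminus\Delta$, and that on $S$
  \begin{equation*}
    h_1/h_2=u^{i_q}v^{j_q}\cdot\unit,\qquad i_q/a_q<\kappa<j_q/b_q.
  \end{equation*}
  Then
  $\sum_{q\in\mathcal Q}(a_qj_q-b_qi_q)\le\mu(P,h_1-\e^\kappa h_2;\ell')$.
\end{Lem}
\begin{proof}
  Fix $q\in\mathcal Q$ and put $p=aj-bi>0$. Since $p\neq0$, we can
  multiply $u$ and $v$ by units so that $\e=u^av^b$ and
  $h_1/h_2=u^iv^j$ on $S$. For real $\e>0$ the equations $u^av^b=\e$,
  $u^iv^j=\e^\kappa$ have exactly $p$ solutions, and these satisfy
  \begin{equation*}
    |u|=\e^{(j-b\kappa)/p},\qquad |v|=\e^{(a\kappa-i)/p}.
  \end{equation*}
  Both exponents are positive, so the solutions tend to $q$. Their
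  images under $\sigma$ are distinct isolated zeros of the system in
  question, and they tend to the origin.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vary}]
  For $P\in R^{N-k}$, consider those $P_i(z,0)$ that are linear forms
  in $x$ alone. Let $V(P)$ be their span and put $e(P)=n-\dim V(P)$.
  This number is unchanged by the perturbations of
  Lemma~\ref{lem:reduce}(2) and by the substitution $\e\mapsto\e^Q$. It
  does not increase when an equation is appended.

  Put $E(k,e)=\sum_{j=0}^e\binom kj$, so that $E(k,-1)=0$ and
  $E(k,e)=E(k-1,e)+E(k-1,e-1)$. We claim that for all chains, all $M$,
  and all $P\in R^{N-k}$ with $\deg P_i\le d_i$ and $e(P)\le e$,
  \begin{equation}\label{eq:claim}
    1+\mu_k(P)\le(\cB+1)^{E(k,e)}.
  \end{equation}
  The theorem follows from the case $k=m$, $e=n$ and
  Lemma~\ref{lem:reduce}(1). For $k=0$ the claim is again the Bezout
  theorem. Let $k\ge1$, and assume as before that $P$ is regular.

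  Every system to which we apply the inductive hypothesis below is
  built from $P$ using integral linear forms and a rational $\kappa$.
  There are countably many such systems. So for almost every $\ell$,
  the tuple $\ell$ is admissible and $\ell'$ avoids the exceptional
  null sets of all of them. Fix such an $\ell$.

  We first bound the number $T$ of ends with $\alpha>0$. Suppose $T>0$.
  At such an end, $\e$ and all the $\pi_j$ are divisible by $u$. Since
  $\fm=(x_1,\dots,x_n,\pi_1,\dots,\pi_m,\e)$, some $x_i$ generates
  $\fm\cO_{X,q}=(v^c)$. Hence there is an integral linear form $y_0$ in
  $x$ with $y_0=v^c\cdot\unit$ at all these ends. Every element of
  $V(P)$ is divisible by $\e$ on $W$, and thus by $u$. So
  $y_0\notin V(P)$, and appending $y_0-\e^\kappa$ to $P$ lowers $e(P)$
  by one. Lemma~\ref{lem:level} with $h_1=y_0$, $h_2=1$ and a small
  $\kappa$ gives $T\le\mu(P,y_0-\e^\kappa;\ell')$. By induction,
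  \begin{equation}\label{eq:T}
    1+T\le(\cB+1)^{E(k-1,e-1)}.
  \end{equation}
  This inequality is also true when $T=0$.

  Now take $J_1$ and $G$ from Lemma~\ref{lem:key}. At an end with
  $\ind_q(t)>0$ we have $J_1/G=u^\alpha v^\beta\cdot\unit$, and the
  interval $(\alpha/a,\beta/b)$ is nonempty. Choose a rational $\kappa$
  in each of these intervals, using one common small value for all the
  ends with $\alpha=0$. At most $1+T$ values are needed. By
  Lemmas~\ref{lem:level} and~\ref{lem:deg} and the inductive
  hypothesis, the sum of $\ind_q(t)$ over the ends assigned to one
  value $\kappa$ is at most
  \begin{equation*}
    \mu(P,J_1-\e^\kappa G;\ell')\le(\cB+1)^{E(k-1,e)}-1.
  \end{equation*}
  By Lemma~\ref{lem:index}, $\mu(P;\ell)$ is at most the sum of the
  positive indices. Hence
  \begin{equation*}
    1+\mu(P;\ell)\le1+(1+T)\bigl((\cB+1)^{E(k-1,e)}-1\bigr)
    \le(1+T)(\cB+1)^{E(k-1,e)}.
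  \end{equation*}
  Together with~\eqref{eq:T}, this proves~\eqref{eq:claim}.
\end{proof}

\subsection{Zeros in a polydisc of fixed size}

\begin{proof}[Proof of Theorem~\ref{thm:disc}]
  We begin with (2). Let $g$ denote the vector of coefficients of the
  $g_{ij}$. Let $\phi(x;g)$ be the value at $\tau=1$ of the solution of
  \begin{equation*}
    \frac{df_j}{d\tau}=\sum_ix_i\,g_{ij}(\tau x,f),\qquad f(0)=0.
  \end{equation*}
  It is holomorphic in $(x,g)$ for $x$ in a fixed polydisc and $g$ in a
  neighborhood of the compact set $\{\|g\|_\infty\le\rho\}$. Any chain
  with coefficients $g$ and $\phi(0)=0$ coincides with $\phi(\cdot;g)$.
  The vectors $g$ for which $\phi(\cdot;g)$ satisfies~\eqref{eq:chain}
  form a closed complex analytic set $\mathcal I$.

  Put $K=(\cB+1)^E$. Suppose that for arbitrarily small $r$ some map
  $F=P(x,\phi(x;g))$, with $g\in\mathcal I$ and $\|g\|_\infty\le\rho$,
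  has at least $K$ isolated zeros in $D_r^n$. After subtracting a small
  regular value we may assume that it has $K$ distinct nondegenerate
  zeros there. After rescaling we may assume that the coefficients of
  $P$ are bounded by $1$.

  Consider the semianalytic set of tuples $(g,P,x^1,\dots,x^K)$ in
  which $g\in\mathcal I$ and the $x^j$ are distinct nondegenerate zeros
  of $P(x,\phi(x;g))$. By compactness its closure contains a point
  $(g^*,P^*,0,\dots,0)$. The curve selection lemma \cite{BM:sub} gives
  a real analytic arc through this point which lies in the set for
  $\e>0$. The components $g(\e)$ and $P(\e)$ extend holomorphically to
  complex $\e$, and $g(\e)$ stays in $\mathcal I$ by the identity
  theorem. We obtain a deformation with $\mu(\psi)\ge K$, contradicting
  Theorem~\ref{thm:vary}.

  For (1), run the same argument with the chain held fixed and
  $K=\cB+1$, and use Theorem~\ref{thm:main}.
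\end{proof}

\subsection{Lower bounds}

The following examples are of a standard kind; compare \cite{Bic} for
the real Pfaffian bound.

\begin{Prop}\label{prop:lower}
  Let $d_1=\max_id_i$. There is a Noetherian system with parameters
  $n,m,\delta,d_1,\dots,d_n$ having an isolated zero of multiplicity at
  least
  \begin{equation*}
    d_1\cdots d_n\,\max\Bigl\{\frac{d_1^m}{(m+1)!},\ \delta^m\Bigr\}.
  \end{equation*}
\end{Prop}
\begin{proof}
  Take $\psi_i=x_i^{d_i}$ for $i\ge2$, and let $\psi_1$ depend only on
  $x_1$. The multiplicity is then $d_2\cdots d_n\ord\psi_1$.

  First let $\phi_j=\exp(c_jx_1)$, with $c_1,\dots,c_m$ linearly
  independent over $\Q$. The functions $x_1,\phi_1,\dots,\phi_m$ are
  algebraically independent. By linear algebra, some nonzero polynomial
  of degree at most $d_1$ in them vanishes to order at least
  $\binom{d_1+m+1}{m+1}-1\ge d_1^{m+1}/(m+1)!$.

  Next put $\phi_0=x_1$, and define $\phi_j(x_1)$ by
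  $\phi_j'=\phi_{j-1}^\delta$ and $\phi_j(0)=0$. Then
  $\psi_1=\phi_m^{d_1}$ has order $d_1(1+\delta+\dots+\delta^m)$.
\end{proof}

\subsection{Concluding remarks}

Theorem~\ref{thm:main} and Proposition~\ref{prop:lower} determine the
growth of the local number of zeros in all the degrees, for a constant
chain. Three questions remain open.

First, we do not know whether the bound $\cB$ persists when the chain
varies. Theorem~\ref{thm:vary} is polynomial in the degrees, but we
have no reason to believe that its exponent is optimal. The loss comes
from the ends at which $t$ has index zero, where $J_1/G$ may have
negative index.

Second, we make no claim that the factor $2^{m(m-1)/2}$ is necessary.
For $n=1$ it is not, by \cite{Bin:morse}.

Third, the radius in Theorem~\ref{thm:disc} comes from a compactness
argument and is not effective, unlike the radius in \cite{Bin:LN}. In
particular our results do not give a bound polynomial in the degrees on
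a polydisc chosen independently of the degrees.

\end{document}
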